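# Uniform effective equidistribution for periodic orbits of perfect groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a periodic orbit of a semisimple group without compact factors in a congruence quotient is approximated, with an error polynomial in $V^{-1}$, by an intermediate periodic orbit of volume at most $V$. The quotient may be noncompact, the centralizer is arbitrary, and no constant depends on the acting group. The result extends to perfect groups. The proof uses property $(\tau)$ at an auxiliary prime and builds on work of Einsiedler, Margulis, Mohammadi and Venkatesh.

## 1. Introduction

By the theorems of Ratner [R] and of Mozes and Shah [MS], a limit of periodic orbits of groups generated by unipotent elements is homogeneous, unless the orbits escape to infinity. Einsiedler, Margulis and Venkatesh [EMV] gave a polynomial rate for this phenomenon when the acting group $H$ is fixed and semisimple and has finite centralizer. Their theorem says that, for every large $V$, a periodic $H$-orbit is within $V^{-\kappa}$ of an intermediate orbit of volume at most $V$. Aka, Einsiedler, Li and Mohammadi [AELM] obtained the first such statement with a centralizer of positive dimension, for $\mathrm{SL}_k(\mathbb R)\times \mathrm{SL}_l(\mathbb R)\subset \mathrm{SL}_{k+l}(\mathbb R)$ with $(k,l)\ne(2,2)$.

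Two later results come closest to ours.

- Wieser [W] allows any fixed semisimple $H$ without compact factors. He proves equidistribution in the *ambient* space, at a rate polynomial in the least discriminant of a proper intermediate orbit. Approximation by intermediate orbits is left as a possible extension in [W, Remark 1.4]. The obstacles named there are that intermediate groups need not be semisimple and that the constants depend on the ambient space.
- Einsiedler, Lindenstrauss, Mohammadi and Wieser [ELMW], extending the case of maximal subgroups in [EMMV], prove approximation by intermediate orbits uniformly in $H$. They treat semisimple adelic periods over number fields and assume that the ambient quotient is *compact*.

We prove approximation by intermediate orbits, uniformly in $H$ and without compactness.

Let $\mathbf G\subset \mathrm{SL}_N$ be a connected semisimple $\mathbb Q$-group, let $G=\mathbf G(\mathbb R)$, let $\Gamma\subset\mathbf G(\mathbb Z)$ be a congruence subgroup, and let $X=G/\Gamma$. Put
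$$\operatorname{ht}(g\Gamma)=\max\{\|gv\|^{-1}:0\neq v\in\mathbb Z^N\},\qquad \operatorname{mht}(\mathcal Q)=\inf_{x\in \mathcal Q}\operatorname{ht}(x).$$
Let $\|f\|_{\rm Lip}$ be the least $C$ such that $|f|\le C$ and $|f(\exp(v)x)-f(x)|\le C\|v\|$ for all $x\in X$ and $v\in \operatorname{Lie}(G)$. An orbit $Sx$ is *periodic* if it carries an $S$-invariant probability measure $\mu_{Sx}$. Its volume is computed with the Haar measure given by the Euclidean norm on $\operatorname{Lie}(S)$.

**Theorem 1.1.** *There exist $\kappa_1>0$, depending only on $N$, and $V_0=V_0(\mathbf G,\Gamma)$ with the following property. Let $H\subset G$ be a connected Lie subgroup which has perfect Lie algebra and is generated by unipotent one-parameter subgroups. Let $Hx_0$ be a periodic orbit and let $V\ge V_0$. Then there is a closed connected subgroup $H\subset S\subset G$ such that $Sx_0$ is periodic, $\operatorname{vol}(Sx_0)\le V$, and*
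$$|\mu_{Hx_0}(f)-\mu_{Sx_0}(f)|\ll \|f\|_{\rm Lip}\operatorname{mht}(Hx_0)\,V^{-\kappa_1}$$
*for every Lipschitz function $f$ on $X$. The implicit constant depends only on $\mathbf G$ and $\Gamma$.*

Every connected semisimple $H$ without compact factors is allowed. The norm $\|f\|_{\rm Lip}$ is dominated by the Sobolev norms of [EMV, AELM], and our height is polynomially comparable to theirs. So Theorem 1.1 gives the theorem of [AELM] for all $(k,l)$, and it gives the extension proposed in [W].

Since nothing depends on $H$, we may apply the theorem to $gHg^{-1}$.

**Corollary 1.2.** *In the setting of Theorem 1.1, for every $g\in G$ there is $H\subset S\subset G$ such that the $gSg^{-1}$-orbit $gSx_0$ is periodic of volume at most $V$, and*
$$|g_*\mu_{Hx_0}(f)-g_*\mu_{Sx_0}(f)|\ll\|f\|_{\rm Lip}\operatorname{mht}(gHx_0)\,V^{-\kappa_1}.$$

For these groups $H$, this is a polynomially effective form of the theorem of Eskin, Mozes and Shah [EMS] on translates.

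We deduce Theorem 1.1 from an arithmetic statement in which compact factors are also allowed. Let $\Gamma(q)\subset \mathrm{SL}_N(\mathbb Z)$ be the principal congruence subgroup of level $q$, and let $X_q=\mathrm{SL}_N(\mathbb R)/\Gamma(q)$. This is a quotient of $\mathrm{SL}_N(\mathbb A)/\mathrm{SL}_N(\mathbb Q)$. A $\mathbb Q$-subgroup $\mathbf M\subset \mathrm{SL}_N$ is *perfect* if it is connected and equal to its commutator subgroup. Let $\widetilde{\mathbf M}$ be its simply connected cover, and let $\mu_{\mathbf M}$ be the image in $X_q$ of the Haar probability measure on $\widetilde{\mathbf M}(\mathbb A)/\widetilde{\mathbf M}(\mathbb Q)$. The height of a subgroup is the height of its Lie algebra, see §2.3.

**Theorem 1.3.** *There exist $\kappa_2>0$ and $V_1$, depending only on $N$, with the following property. Let $\mathbf H\subset\mathbf G\subset\mathrm{SL}_N$ be $\mathbb Q$-groups with $\mathbf H$ perfect, and let $V\ge V_1(q\operatorname{ht}\mathbf G)^{1/\kappa_2}$. Then there is a perfect $\mathbb Q$-group $\mathbf H\subset\mathbf M\subset\mathbf G$ with $\operatorname{ht}\mathbf M\le V$ such that $\operatorname{Lie}(\mathbf H)$ generates $\operatorname{Lie}(\mathbf M)$ as an ideal and*
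$$|\mu_{\mathbf H}(f)-\mu_{\mathbf M}(f)|\ll_N\|f\|_{\rm Lip}V^{-\kappa_2}$$
*for every Lipschitz function $f$ on $X_q$.*

This is a version over $\mathbb Q$ of [ELMW, Theorem 1.2], with no anisotropy assumption and for perfect groups. We make no attempt to optimize the exponents.

The outline of the proof comes from earlier work. As in [EMMV], we use a copy of $\mathrm{SL}_2(\mathbb Q_p)$ at a prime of logarithmic size. As in [EMV], spectral gap gives many generic points, and Ratner's polynomial divergence turns nearby generic points into almost invariance. As in [W, ELMW], a closing lemma shows that the almost invariance fills up the relevant intermediate group.

Two steps are done differently. First, we record almost invariance by a Lie ring over $\mathbb Z_p$, which need not be a direct summand. Effective generation then reduces to Nakayama's lemma (§5), and the displacement between two nearby good points preserves a fixed $\mathbb Z_p$-lattice (§6). Second, preserving a lattice is a linear condition. So in place of the closing lemma of [LMMSW] we can argue directly with associative algebras (§7). Neither step needs the intermediate group to be reductive, and this lets us iterate the result inside the class of perfect groups (§8).

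## 2. Notation and preliminaries

### 2.1. Constants

Unless stated otherwise, the constants in $\ll$ and $O(\cdot)$ depend only on $N\geq2$. So do the positive integers $A_1,A_2,\dots$. We only use primes $p\ge p_0$, where $p_0=p_0(N)$ is large enough for finitely many requirements below. No exponent depends on $p_0$. The main parameter $R$ is at least $p$, so a bounded factor can be absorbed into one power of $R$.

### 2.2. Setup

For a prime $p\nmid q$ put $\hat G=\mathrm{SL}_N(\mathbb R)\times\mathrm{SL}_N(\mathbb Q_p)$. Let $\hat\Gamma$ be the level $q$ subgroup of $\mathrm{SL}_N(\mathbb Z[1/p])$, and let $Y=\hat G/\hat\Gamma$. Then $Y$ is a quotient of $\mathrm{SL}_N(\mathbb A)/\mathrm{SL}_N(\mathbb Q)$, and $X_q=\mathrm{SL}_N(\mathbb Z_p)\backslash Y$. Functions on $X_q$, such as $\operatorname{ht}$, are also regarded as functions on $Y$.

We use Euclidean norms over $\mathbb R$ and maximum norms over $\mathbb Q_p$, and we put $|g|=\max(\|g\|,\|g^{-1}\|)$. Fix a right invariant Riemannian metric $d_\infty$ on $\mathrm{SL}_N(\mathbb R)$ and define
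$$\operatorname{dist}(g)=\min\{1,\max(d_\infty(g_\infty,e),\|g_p-1\|)\},\qquad \operatorname{dist}(x,y)=\min\{\operatorname{dist}(g):gx=y\}.$$
The group $\mathrm{SL}_N(\mathbb Z_p)$ acts on $Y$ by isometries, and $h\in \mathrm{SL}_N(\mathbb Q_p)$ acts with Lipschitz constant at most $|h|^2$. For probability measures on $Y$, let $\|\nu-\nu'\|$ be the supremum of $|\nu(f)-\nu'(f)|$ over $1$-Lipschitz $f$ with $|f|\le1$.

By reduction theory every $h\in\hat G$ can be written as
$$h=b\lambda,\qquad \lambda\in\mathrm{SL}_N(\mathbb Z[1/p]),\quad b_p\in \mathrm{SL}_N(\mathbb Z_p),\quad |b_\infty|\ll\operatorname{ht}(h\hat\Gamma)^{O(1)}.\tag{2.1}$$
Hence, for $T\geq1\geq\epsilon>0$,
$$\{\operatorname{ht}\le T\}\text{ is covered by }\ll(pqT/\epsilon)^{O(1)}\text{ sets of diameter}\le\epsilon.\tag{2.2}$$

We will use finitely many representations $\mathcal W$ of $\mathrm{SL}_N$, defined over $\mathbb Z$ and depending only on $N$. For $x=h\hat\Gamma$ put $\mathcal W_x=h\mathcal W(\mathbb Z[1/p])\subset\mathcal W(\mathbb R)\times\mathcal W(\mathbb Q_p)$. By (2.1),
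$$0\ne w\in\mathcal W_x,\quad \|w_p\|\le1\quad\Longrightarrow\quad\|w_\infty\|\gg\operatorname{ht}(x)^{-O(1)}.\tag{2.3}$$

### 2.3. Heights and periods

The height of a rational subspace $\mathfrak m$ is the norm of a primitive integer vector $v_{\mathfrak m}\in\bigwedge^{\dim\mathfrak m}\mathfrak m$. We use two standard facts freely. The lattice $\mathfrak m(\mathbb Z)$ has a basis of vectors of norm $\ll\operatorname{ht}\mathfrak m$. Kernels and images of integer matrices of bounded size with entries at most $T$ have height $\ll T^{O(1)}$.

A perfect Lie subalgebra of $\mathfrak{sl}_N$ is algebraic. A perfect group $\mathbf M$ has no nontrivial characters, and $\widetilde{\mathbf M}=\mathbf L\ltimes\mathbf U$ with $\mathbf L$ simply connected semisimple and $\mathbf U$ unipotent. We write $\mathfrak m=\operatorname{Lie}(\mathbf M)$, and $\hat\mu_{\mathbf M}$ for the image in $Y$ of the Haar probability measure on $\widetilde{\mathbf M}(\mathbb A)/\widetilde{\mathbf M}(\mathbb Q)$.

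Strong approximation [PR, Theorem 7.12] has two consequences.

- If every $\mathbb Q$-simple factor of $\mathbf L$ is isotropic over $\mathbb R$, then $\mu_{\mathbf M}$ is the invariant probability measure on $\mathbf M(\mathbb R)^0\Gamma(q)/\Gamma(q)$.
- If every such factor is isotropic over $\mathbb Q_p$, then $\hat\mu_{\mathbf M}$ is the invariant probability measure on $\hat M\hat\Gamma/\hat\Gamma$, where $\hat M$ is the image of $\widetilde{\mathbf M}(\mathbb R)\times\widetilde{\mathbf M}(\mathbb Q_p)$.

The cokernel of $\widetilde{\mathbf M}(\mathbb Q_p)\to\mathbf M(\mathbb Q_p)$ has bounded exponent. So $\hat M$ contains the pro-$p$ group $\exp(p\mathfrak m(\mathbb Z_p))$.

### 2.4. Good primes

A prime $p\ge p_0$ with $p\nmid q$ is *good* for a perfect group $\mathbf M$ if $\mathfrak m(\mathbb Z_p)$ contains an $\mathfrak{sl}_2$-triple $(E,Z,F)$ such that $E$ generates $\mathfrak m(\mathbb Q_p)$ as an ideal. The next lemma plays the role of the construction of good places in [EMMV].

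**Lemma 2.1.** *A nontrivial perfect group $\mathbf M$ has a good prime $p\ll\log(2q\operatorname{ht}\mathbf M)$.*

*Proof.* Let $d=\dim\mathbf M$. The bases of perfect $d$-dimensional Lie subalgebras of $\mathfrak{sl}_N$ form a locally closed $\mathbb Q$-subvariety $\mathcal Y\subset\mathfrak{sl}_N^d$. Let $\mathcal Y'\subset \mathcal Y$ be closed and irreducible, and let $\mathcal R$ be the subring of $\mathbb Q(\mathcal Y')$ generated by the coordinates.

The Lie algebra spanned by the generic point of $\mathcal Y'$ has a Levi subalgebra. This subalgebra comes from a homomorphism of a semisimple $\mathbb Q(\mathcal Y')$-group into $\mathrm{SL}_N$. For some nonzero $P\in\mathcal R$, the group extends to a semisimple group scheme over $\mathcal R[1/P]$, and the homomorphism and the Levi decomposition extend as well [C, §3.1]. By Noetherian induction, $\mathcal Y$ is covered by finitely many such sets $\mathcal Y'\cap\{P\ne0\}$, and these depend only on $N$ and $d$.

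Let $y$ be a basis of $\mathfrak m(\mathbb Z)$ of norm $\ll\operatorname{ht}\mathbf M$, and take one of these sets containing $y$. Then $P(y)$ is a nonzero integer of size $\ll(\operatorname{ht}\mathbf M)^{O(1)}$. By Chebyshev's estimate there is a prime $p\geq p_0$ of the required size that does not divide $qP(y)$.

Evaluation at $y$ gives a semisimple group scheme over $\mathbb Z_p$ with a homomorphism to $\mathrm{SL}_N$, whose generic fibre maps onto a Levi subgroup of $\mathbf M$. Such a group scheme is quasi-split, so over an unramified extension it has a Galois stable pinning [C, §§5.2, 7.2]. The principal triple of this pinning is integral and Galois invariant. Its element $E$ generates the Levi subalgebra as an ideal. Finally, an ideal of a perfect Lie algebra that contains a Levi subalgebra is the whole algebra. ∎

Given a good prime, let $\theta:\mathrm{SL}_2\to\mathbf M$ integrate the triple. Let $R\geq p$ be a power of $p$, and write $\varpi$ for $R$ viewed in $\mathbb Q_p$, so that $|\varpi|_p=R^{-1}$. Put
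$$L=\theta(\mathrm{SL}_2(\mathbb Q_p)),\quad K=\theta(\mathrm{SL}_2(\mathbb Z_p)),\quad u(t)=\exp(tE),\quad a=\theta(\operatorname{diag}(\varpi^{-1},\varpi)).$$
For $j\ge 1$ let $K_j\subset K$ be the image of the subgroup of level $\varpi^j$. The group $K$ is generated by $\exp(\mathbb Z_pE)$ and $\exp(\mathbb Z_pF)$, so it lies in $\mathrm{SL}_N(\mathbb Z_p)$. Also $K_j\equiv1\bmod\varpi^j$ and $[K:K_j]\le R^{3j}$.

### 2.5. Weights

Put $\mathfrak g=\mathfrak{sl}_N(\mathbb Z_p)$. *Weights* are eigenvalues of $Z$. They are bounded integers on each $\mathcal W$, and less than $2N$ in absolute value on $\mathfrak g$. The element $a$ multiplies a vector of weight $d$ by $\varpi^{-d}$.

A $\mathbb Z_p$-submodule of $\mathcal W(\mathbb Z_p)$ is *$\theta$-stable* if it is stable under $E$ and $F$. Since $p\ge p_0$, the projections to weight spaces and to isotypic components are polynomials in $E,F$ over $\mathbb Z_p$. Hence a $\theta$-stable module is the direct sum of its components and is generated by its highest weight vectors. The norm of a vector is the maximum of the norms of its components.

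We write $w=w_0+w_1$, where $w_0$ is $L$-fixed and $w_1$ lies in the nontrivial isotypic components. Accordingly $\mathfrak g=\mathfrak g_0\oplus\mathfrak g_1$. For $m\ge0$ and $\xi\in Ka^mK$,
$$|\xi|\le R^{Nm},\qquad \varpi^{2Nm}\operatorname{Ad}(\xi)\text{ preserves every $\theta$-stable submodule of }\mathfrak g.\tag{2.4}$$

Let $P$ be a vector-valued polynomial of degree at most $D<p$. Its supremum on $\mathbb Z_p$ is the largest norm of a coefficient. In particular, if $w$ is isotypic of highest weight $d$, then
$$\text{the weight $d$ component of }u(t)w\text{ has supremum }\|w\|\text{ over }t\in\mathbb Z_p.\tag{2.5}$$
Factoring a coordinate of $P$ into linear factors shows that, for any ball $I\subset\mathbb Q_p$,
$$|\{t\in I:\|P(t)\|\le\epsilon\sup\nolimits_I\|P\|\}|\le D\epsilon^{1/D}|I|.\tag{2.6}$$

### 2.6. Spectral input

We use property $(\tau)$ in the following uniform form; see [Cl], [GMO, Theorem 1.11] and [EMMV, §4].

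$(\tau)$ *Let $\mathbf L$ be a simply connected, absolutely almost simple group over a number field $k$, isotropic at a finite place $v$. Then the $M_0$-th tensor power of the representation of $\mathbf L(k_v)$ on $L^2_0(\mathbf L(\mathbb A_k)/\mathbf L(k))$ is tempered, where $M_0$ depends only on $\dim\mathbf L$.*

Let $e_j$ denote averaging over $K_j$.

**Lemma 2.2.** *Let $p$ be good for a perfect group $\mathbf M$. Then $u(\mathbb Q_p)$ acts ergodically on $(Y,\hat\mu_{\mathbf M})$. Moreover, on $L^2_0(\hat\mu_{\mathbf M})$ we have*
$$\|e_ja^me_j\|\le R^{3j-|m|/A_1}\qquad(j\ge1,\ m\in\mathbb Z).$$

*Proof.* Lift $\theta$ to $\widetilde{\mathbf M}=\mathbf L\ltimes\mathbf U$. Conjugating by $\mathbf U(\mathbb Q_p)$ does not change the isomorphism class of the representations below, so we may assume that the image of $\theta$ lies in $\mathbf L$. It projects nontrivially to every $\mathbb Q_p$-simple factor. Let $\pi_0$ and $\pi$ be the representations of $\mathrm{SL}_2(\mathbb Q_p)$ on $L^2_0(\mathbf L(\mathbb A)/\mathbf L(\mathbb Q))$ and on $L^2_0(\widetilde{\mathbf M}(\mathbb A)/\widetilde{\mathbf M}(\mathbb Q))$.

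Almost every irreducible constituent of the first space under $\mathbf L(\mathbb Q_p)$ is a tensor product over the $\mathbb Q_p$-simple factors, and $(\tau)$ applies to at least one factor. Temperedness is preserved by restriction to closed subgroups and by tensoring with any unitary representation. Hence $\pi_0^{\otimes M_0}$ is tempered for some $M_0\ll1$.

Next, $\pi$ is weakly contained in $1\oplus\pi_0$, by the restriction argument of Burger and Sarnak [BS]. Let $\mathbb A^p$ be the adeles away from $p$. Translate the Haar measure of $\mathbf L(\mathbb A)/\mathbf L(\mathbb Q)$ inside $\widetilde{\mathbf M}(\mathbb A)/\widetilde{\mathbf M}(\mathbb Q)$ by elements of $\mathbf U(\mathbb A^p)$. Each translate is $\mathbf L(\mathbb Q_p)$-invariant, and its $L^2$-space is $1\oplus\pi_0$. Average these translates over a Følner sequence of $\mathbf U(\mathbb A^p)$. The fibres over $\mathbf L(\mathbb A)/\mathbf L(\mathbb Q)$ are compact, and $\mathbf U(\mathbb A^p)$ is uniquely ergodic on each of them by strong approximation. So the averages converge to the Haar measure. Applying this to matrix coefficients of functions in $C_c$ gives the weak containment.

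The representation $\pi$ has no invariant vectors. By the Mautner phenomenon, such a vector is invariant under the group $J$ generated by the two horospherical subgroups of $a$ in $\widetilde{\mathbf M}(\mathbb Q_p)$. This group is normal, and it is open because $E$ generates $\mathfrak m(\mathbb Q_p)$ as an ideal. So $J$ contains $\mathbf L(\mathbb Q_p)$ by the Kneser–Tits theorem [PR, §7.2], and then $J=\widetilde{\mathbf M}(\mathbb Q_p)$ because $\mathbf M$ is perfect. Strong approximation now shows that the vector is zero.

It follows that $\pi$ is weakly contained in $\pi_0$, so $\pi^{\otimes M_0}$ is tempered. Its matrix coefficients therefore vanish at infinity, which gives ergodicity. For $K_j$-invariant unit vectors $\phi,\psi$, the bound of Cowling, Haagerup and Howe [CHH] gives
$$|\langle a^m\phi,\psi\rangle|\le[K:K_j]\,\Xi(\operatorname{diag}(\varpi^{-m},\varpi^m))^{1/M_0}.$$
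The Harish-Chandra function satisfies $\Xi(\operatorname{diag}(p^{-n},p^n))\le(2n+1)p^{-n}\le p^{-n/2}$ for $n\geq 0$. Since $L_0^2(\hat\mu_{\mathbf M})$ embeds in $\pi$, the lemma follows with $A_1=2M_0$. ∎

## 3. Intermediate subgroups of small height

Let $\mathbf H$ be perfect, with Lie algebra $\mathfrak h$. A $\mathbb Q$-subalgebra $\mathfrak h\subset\mathfrak m\subset\mathfrak{sl}_N$ is *$T$-minimal* if every proper $\mathbb Q$-subalgebra of $\mathfrak m$ containing $\mathfrak h$ has height greater than $T$.

**Lemma 3.1.** *Let $R\ge2$ and $\operatorname{ht}\mathfrak m\le R$. If $\mathfrak m$ is $R^{A_2}$-minimal, then $\mathfrak m$ is perfect and $\mathfrak h$ generates it as an ideal.*

*Proof.* The subalgebra $[\mathfrak m,\mathfrak m]$ contains $\mathfrak h$ and has height at most $R^{O(1)}$. So it equals $\mathfrak m$. It remains to show that every maximal $\mathbb Q$-ideal of $\mathfrak m$ has height at most $R^{O(1)}$.

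Such an ideal contains the radical, which is the kernel of the trace form and so has height at most $R^{O(1)}$. The semisimple quotient $\mathfrak l$ therefore has a basis, lifted from vectors of norm at most $R^{O(1)}$, with integer structure constants of size at most $R^{O(1)}$.

The commutant of $\operatorname{ad}\mathfrak l$ is a product of number fields, one for each $\mathbb Q$-simple factor. It is spanned by integer matrices of size at most $R^{O(1)}$, and some bounded integer combination $z$ of them generates it. The maximal ideals of $\mathfrak l$ are the images of the matrices $P(z)$, where $P$ is a monic irreducible factor of the characteristic polynomial of $z$. These polynomials have integer coefficients of size at most $R^{O(1)}$, which proves the bound. ∎

We also need a quantitative form of Chevalley's theorem.

**Lemma 3.2.** *There is a representation $\mathcal W$, depending only on $N$, such that every perfect $\mathbf M$ is the stabilizer of some $w\in\mathcal W(\mathbb Z)$ with $\|w\|\ll(\operatorname{ht}\mathbf M)^{O(1)}$.*

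*Proof.* The algebra $\mathfrak m(\mathbb C)$ has a basis $v_1,\dots,v_d$ of nilpotent matrices, and $\mathbf M$ is the closure of the image of $(t_i)\mapsto\prod\exp(t_iv_i)$. So $\mathbf M$ has bounded degree. It is therefore the zero set of polynomials of degree at most $D=D(N)$.

Let $\varrho$ be the sum of the tensor powers of order $0,\dots,D$ of the standard representation. Let $\mathcal B$ be the linear span of $\varrho(\mathbf M)$. It is the unital associative algebra generated by $d\varrho(\mathfrak m)$, so it is spanned by products of bounded length and has height $\ll(\operatorname{ht}\mathbf M)^{O(1)}$.

Polynomials of degree at most $D$ in $g$ are linear functions of $\varrho(g)$. Hence $\varrho(g)\mathcal B=\mathcal B$ if and only if $g\in\mathbf M$. As $\mathbf M$ has no nontrivial characters, we may take $w=v_{\mathcal B}$. ∎

## 4. Consequences of nondivergence

**Lemma 4.1** (Mass in the cusp)**.** *If $p$ is good for $\mathbf M$, then $\hat\mu_{\mathbf M}(\operatorname{ht}>T)\ll p^{2N}T^{-1/N^2}$.*

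*Proof.* We use the nondivergence theorem of Kleinbock and Tomanov [KT] in the following form. Let $g\in\hat G$ and let $I\subset\mathbb Q_p$ be a ball. Suppose that for each nonzero primitive submodule $\Delta\subset\mathbb Z[1/p]^N$, the covolume of $u(t)g\Delta$ is a $(C,\alpha)$-good function of $t\in\mathbb Q_p$ with supremum at least $\rho$ on $I$, where $0<\rho<1$. Then, for $T\geq 1/\rho$, the proportion of $t\in I$ with $\operatorname{ht}(u(t)g\hat\Gamma)>T$ is at most $NCp^{2N}(\rho T)^{-\alpha}$. Here $p$ bounds the Federer constant of $\mathbb Q_p$, whose Besicovitch constant is $1$.

By (2.6) we may take $C=N^2$ and $\alpha=1/N^2$. If $g$ is close to the identity and $0\in I$, we may take $\rho=1/2$. The corresponding points $g\hat\Gamma$ form a set of positive $\hat\mu_{\mathbf M}$-measure. Letting $I$ exhaust $\mathbb Q_p$, we conclude by Lemma 2.2 and the mean ergodic theorem. ∎

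**Lemma 4.2.** *Let $\mathbf M$ be perfect. Suppose that $x$ and $gx$ lie in the orbit of the identity coset of $Y$ under $\mathbf M(\mathbb R)\times\mathbf M(\mathbb Q_p)$, and that*
$$\operatorname{dist}(g)\le(2+\operatorname{ht}(x)\operatorname{ht}\mathbf M)^{-A_3}.$$
*Then $g=\exp(v)$ with $v\in\mathfrak m(\mathbb R)\times\mathfrak m(\mathbb Z_p)$, $\|v_\infty\|\ll \operatorname{dist}(g)$ and $\|v_p\|\le\operatorname{dist}(g)$. The corresponding statement holds for the orbit of $\mathbf M(\mathbb R)$ in $X_q$.*

*Proof.* Let $w$ be as in Lemma 3.2, embedded diagonally. It lies in both $\mathcal W_x$ and $\mathcal W_{gx}$, so $g^{-1}w-w\in\mathcal W_x$. By (2.3) this vector is zero. Thus $g$ fixes $w$. Since $g$ is close to the identity, $\log g$ annihilates $w$. The proof in $X_q$ is the same. ∎

Put $\mathsf B_j=\{\exp(v):v\in\mathfrak m(\mathbb R)\times\mathfrak m(\mathbb Q_p),\ \|v_\infty\|,\|v_p\|\le R^{-j}\}\subset\hat M$.

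**Lemma 4.3.** *Let $\mathbf M$ be perfect and nontrivial.*

1. *Let $p$ be good for $\mathbf M$, let $R\ge\max(p,q,\operatorname{ht}\mathbf M)$ and let $j\geq1$. If $x\in\hat M\hat\Gamma/\hat\Gamma$ and $\operatorname{ht}(x)\le R^j$, then $\hat\mu_{\mathbf M}(\mathsf B_jx)\ge R^{-O(j)}$.*
2. *If $\mu_{\mathbf M}$ is carried by $\mathbf M(\mathbb R)^0\Gamma(q)/\Gamma(q)$, then this orbit has volume $\ll(q\operatorname{ht}\mathbf M)^{O(1)}$.*

*Proof.* By Lemma 4.1, half of the mass lies at height at most $R^{O(1)}$. By (2.2) and Lemma 4.2, there is a point $y$ of the orbit with $\hat\mu_{\mathbf M}(\mathsf B_1y)\ge R^{-O(1)}$. So the Haar measure $m$ of $\hat M$ that induces $\hat\mu_{\mathbf M}$ satisfies $m(\mathsf B_1)\ge R^{-O(1)}$. Hence $m(\mathsf B_i)\ge R^{-O(i)}$ for all $i\geq1$. By (2.1), $\mathsf B_i$ injects at $x$ for some $i$ with $j\le i\ll j$. This proves (1).

For (2), take $p$ from Lemma 2.1 and argue in the same way in $X_q$. We find a piece of the orbit of volume $\ll1$ whose $\mu_{\mathbf M}$-measure is $\gg(q\operatorname{ht}\mathbf M)^{-O(1)}$. ∎

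From here until the end of §7 we fix a perfect group $\mathbf H$, a good prime $p$ with its triple, and a power $R\ge\max(p,q)$ of $p$. We write $\mu=\hat\mu_{\mathbf H}$. We also let $\mathcal W$ be the exterior algebra of $\operatorname{End}(\mathfrak{sl}_N)$, on which $g\in \mathrm{SL}_N$ acts through left multiplication by $\operatorname{Ad}(g)$.

The next lemma says that at most points, a short vector which is almost fixed by $L$ is exactly fixed by $\mathbf H$. It is a simple instance of the linearization method of Dani and Margulis [DM], made effective in [LMMS].

**Lemma 4.4.** *There is a set $\Omega_1\subset\hat H\hat\Gamma/\hat\Gamma$ with $\mu(\Omega_1)\ge 9/10$ and the following property. Let $h\in\hat H$ with $h\hat\Gamma\in\Omega_1$, let $i\ge1$ be an integer, and let $w\in\mathcal W(\mathbb Z[1/p])$. If*
$$\|h_\infty w\|\le R^i,\qquad\|h_pw\|\le1,\qquad\|(h_pw)_1\|\le R^{-A_4i},$$
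*then $w$ is fixed by $\mathbf H$.*

*Proof.* If $E$ annihilates $h_pw$ for all $h_p\in\mathbf H$, then $w$ is annihilated by the ideal generated by $E$, so $w$ is $\mathbf H$-fixed. Otherwise these $h_p$ form a proper subvariety of $\mathbf H$, which is a null set. After removing a null set, we therefore only have to exclude vectors $w\in\mathcal W_x$ for which $w_p$ is not fixed by $u(\mathbb Q_p)$.

Fix $i$, and for $\ell\ge0$ put $U_\ell=u(p^{-\ell}\mathbb Z_p)$. For such a vector with $\|w_p\|\le1$, let $\ell(w)$ be the largest $\ell$ with $U_\ell w_p\subset\mathcal W(\mathbb Z_p)$. Let $n_\ell(x)$ count these $w\in\mathcal W_x$ with $\|w_\infty\|\le R^i$ and $\ell(w)=\ell$. Let $n'_\ell(x)$ count those among them with $\|(w_p)_1\|\le R^{-A_4i}$. The function $n_\ell$ is $U_\ell$-invariant.

Let $D\ll1$ bound the degrees of the polynomials $t\mapsto (u(t)w_p)_1$. If $\ell(w)=\ell$, this polynomial has supremum greater than $1$ on $p^{-\ell-1}\mathbb Z_p$, and so at least $p^{-D}$ on $p^{-\ell}\mathbb Z_p$. By (2.6),
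$$\int_{U_\ell}n'_\ell(ux)\,du\le\epsilon\, n_\ell(x),\qquad\epsilon=DpR^{-A_4i/D},$$
where $du$ is the Haar probability measure.

By Lemma 4.1 choose $T=R^{O(i)}$ with $\mu(\operatorname{ht}>T)\le R^{-i}$. Let $Y_\ell$ be the $U_\ell$-invariant set of $x$ such that $\operatorname{ht}(ux)\le T$ for at least half of the $u\in U_\ell$. The martingale maximal inequality gives $\mu(\bigcap_\ell Y_\ell)\ge1-2R^{-i}$. Moreover, by (2.3),
$$\sum_\ell\int_{Y_\ell}n'_\ell\,d\mu\le\epsilon\sum_\ell\int_{Y_\ell}n_\ell\,d\mu\le2\epsilon\int_{\operatorname{ht}\le T}\sum_\ell n_\ell\,d\mu\le\epsilon R^{O(i)}.$$
This is at most $R^{-i}$ if $A_4$ is large. So the exceptional set for $i$ has measure at most $3R^{-i}$. Summing over $i$ proves the lemma. ∎

## 5. Effective generation of a Lie ring

For $g\in\hat G$ put $\delta(g)=\|g_*\mu-\mu\|$, so that $\delta(g)\le\operatorname{dist}(g)$. For $g,g'\in\mathrm{SL}_N(\mathbb Z_p)$, $h\in L$, and $c\in\hat G$ with $\operatorname{dist}(c)<1$, we have
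$$\begin{gathered}\delta(gg')\le\delta(g)+\delta(g'),\qquad\delta(g^{-1})=\delta(g),\\ \delta(hgh^{-1})\le|h|^2\delta(g),\qquad\delta(cgc^{-1})\ll\delta(c)+\delta(g).\end{gathered}\tag{5.1}$$

For $n\in\mathbb Z$ define
$$\mathcal N_n=\{v\in\mathfrak g\text{ nilpotent}:\delta(\exp(tv))\le R^{-n}\text{ for all }t\in\mathbb Z_p\}.$$
Let $\Lambda_n\subset\mathfrak g$ be the Lie ring over $\mathbb Z_p$ generated by $\mathcal N_n$. These rings decrease with $n$. They contain $E$ and $F$, so they are $\theta$-stable.

For any Lie ring $\Lambda\subset\mathfrak g$, the set $\exp(p\Lambda)$ is a uniform pro-$p$ group. Its subgroups $\exp(p^i\Lambda)$ are normal, and $\exp$ matches their cosets with the cosets of $p^i\Lambda$. If $v_1,\dots,v_d$ is a basis of $\Lambda$, every element of $\exp(p\Lambda)$ has the form $\prod\exp(t_iv_i)$ with $t_i\in p\mathbb Z_p$. See [DDMS, Chapters 4 and 9].

**Lemma 5.1.**

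1. *If $g\in\exp(p\Lambda_n)$, then $\delta(g)\ll R^{-n}$.*
2. *Let $v\in\mathfrak g$ be a weight vector of nonzero weight, and let $i\ge1$. If $\varpi^iv\in\Lambda_n$, then $v\in\mathcal N_{n-5Ni}$.*
3. *Let $v\in\mathfrak g$ be a sum of vectors of positive weights. If $\delta(\exp v)\le R^{-n}$, then $v\in\Lambda_{n-A_5}$.*

*Proof.* (1) For nilpotent $v$, each of $\operatorname{ad}v$ and $\operatorname{Ad}(\exp v)$ is a polynomial over $\mathbb Z_p$ in the other. Hence $\Lambda_n$ is spanned by the vectors $\operatorname{Ad}(\sigma)v$, where $v\in\mathcal N_n$ and $\sigma$ is a word in $\exp(\mathcal N_n)$.

The space $\Lambda_n/p\Lambda_n$ has dimension less than $N^2$. The subspaces spanned using words of length at most $0,1,2,\dots$ increase strictly until they fill it. By Nakayama's lemma, $\Lambda_n$ has a basis $v_1,\dots,v_d$ of vectors of this form with words of length less than $N^2$. By (5.1), $\delta(\exp(tv_i))\ll R^{-n}$ for all $t\in\mathbb Z_p$, and (1) follows.

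(2) Let $d$ be the weight. Then $\exp(tv)$ is conjugate by $a^{\pm(i+1)}$ to $\exp(t\varpi^{|d|(i+1)}v)$, which lies in $\exp(p\Lambda_n)$. So $\delta(\exp(tv))\ll R^{2N(i+1)-n}$, which proves (2).

(3) We use downward induction on the lowest weight $d$ occurring in $v$. Let $v_d$ be the corresponding component, and let $\tau=\theta(\operatorname{diag}(2,1/2))\in K$. Starting from $g=\exp(v)$, replace $g$ by $(\tau g\tau^{-1})g^{-2^{d'}}$ successively for $d'=d+1,\dots,2N$.

Suppose that before step $d'$, the vector $\log g$ is a multiple of $v_d$ plus terms of weight at least $d'$. By the Campbell–Hausdorff formula, this step multiplies the first term by $2^d-2^{d'}$ and removes the term of weight $d'$. So we end with $\exp(\lambda v_d)$, where $\lambda$ is a bounded nonzero integer and hence a unit in $\mathbb Z_p$. By (5.1), $\delta(\exp(\lambda v_d))\ll R^{-n}$.

Conjugating by $\theta(\operatorname{diag}(s,s^{-1}))$ with $s\in1+p\mathbb Z_p$ gives $\delta(\exp((s^d-1)\lambda v_d))\ll R^{-n}$. As $s^d-1$ runs through $p\mathbb Z_p$, we get $pv_d\in\mathcal N_{n-1}$. By (2), $v_d\in\mathcal N_{n-O(1)}$.

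Now $\exp(-v_d)\exp(v)=\exp(v')$, where $v'$ has only weights greater than $d$ and $\delta(\exp v')\le R^{-n+O(1)}$. By induction $v'\in\Lambda_{n-O(1)}$. Finally, $v$ is a Lie polynomial in $v_d$ and $v'$ with coefficients in $\mathbb Z_p$. ∎

We now choose a range of scales in which no new direction appears.

**Lemma 5.2.** *For every integer $B'\ge2$ there are an integer $1\le n\le B'^{\,N^2}$ and a $\theta$-stable decomposition $\mathfrak g=\mathfrak w\oplus\mathfrak r\oplus\mathfrak g_0$ such that $E\in\mathfrak w\subset\Lambda_{B'n}$ and*
$$\Lambda_{n+5Ni}\subset\mathfrak w\oplus\varpi^i\mathfrak r\oplus\mathfrak g_0\qquad\text{whenever }i\geq1\text{ and }n+5Ni\le B'n.$$

*Proof.* Let $\beta(n)$ be the dimension of the image of $\Lambda_n\cap\mathfrak g_1$ in $\mathfrak g_1/p\mathfrak g_1$. It is nonincreasing and less than $N^2$. So $\beta(n)=\beta(B'n)$ for some power $n\le B'^{\,N^2}$ of $B'$.

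For each $d\ge1$, choose highest weight vectors of weight $d$ in $\Lambda_{B'n}$ whose reductions form a basis of the reduction of all such vectors. For $d=2$ we include $E$, which is nonzero modulo $p$ because $Z=[E,F]$ has a bounded nonzero integer eigenvalue. Complete the chosen vectors to a basis of the highest weight vectors of weight $d$ in $\mathfrak g$. Let $\mathfrak w$ be generated by the chosen vectors and $\mathfrak r$ by the added ones.

Suppose the inclusion fails for some $i$. The ring $\Lambda_{n+5Ni}$ is $\theta$-stable and contains $\mathfrak w$. So it contains $\varpi^iv$ for some highest weight vector $v\in\mathfrak r\setminus p\mathfrak r$. By Lemma 5.1(2), $v\in\Lambda_n$. This contradicts $\beta(n)=\beta(B'n)$. ∎

## 6. From generic points to an invariant lattice

For $x\in Y$, $k\in K$ and $m,j\ge1$, let $\nu_{m,j,k}(x)$ be the distribution of $a^mk'x$, where $k'$ is uniform in $K_jk$. Given an integer $\bar m\geq A_6$, put
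$$\Psi(x)=\min\Big\{1,\ \max R^{j-1}\|\nu_{m,j,k}(x)-\mu\|\Big\},$$
where the maximum is over $k\in K$, $j\geq 1$ and $A_6j\le m\le\bar m$. We call $x$ *generic* if $\Psi(x)<1$. By (2.4), $\Psi$ is $R^{3N\bar m-1}$-Lipschitz.

**Lemma 6.1** (Cf. [EMV], §9)**.** *For a suitable $A_6$ and every $\bar m$ we have $\mu(\Psi)\le1/20$.*

*Proof.* Fix $j$. By Lemma 4.1 and (2.2), we can partition $Y$ into $R^{O(j)}$ sets $P$ that are $K_j$-invariant, one of measure at most $R^{-j}$ and the others of diameter $\ll R^{-j}$. Then $\|\nu_{m,j,k}(x)-\mu\|\ll R^{-j}+\Phi_{m,j}(x)$, where
$$\Phi_{m,j}(x)=\sum_{k\in K_j\backslash K}\sum_P|\nu_{m,j,k}(x)(P)-\mu(P)|.$$
By Lemma 2.2, each summand has $L^2(\mu)$-norm at most $R^{3j-m/A_1}$. Therefore
$$\mu(\Psi)\ll R^{-1}+\sum_{j\ge1}\sum_{m\ge A_6j}R^{O(j)-m/A_1}.$$
If $A_6$ is large, this is $\ll R^{-1}$. ∎

In the next proposition it is important that $A_7$ does not depend on $B$.

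**Proposition 6.2.** *For every integer $B\ge1$ there are an integer $1\le n\ll_B1$, a $\theta$-stable Lie ring $\Lambda\subset\Lambda_{Bn}$ containing $Z$, and a set $\Omega_2$ with $\mu(\Omega_2)\ge3/4$, such that the following holds. If $x,gx\in\Omega_2$ and $\operatorname{dist}(g)\le R^{-A_7n}$, then $\operatorname{Ad}(g_p)$ preserves $\Lambda+\varpi^{Bn}\mathfrak g$.*

*Proof.* Apply Lemma 5.2 with $B'=63N^3A_6B$. Put
$$\ell=Bn,\qquad \bar m=21N^2A_6\ell,\qquad j_0=n+5N(2N+1)+A_5+2,$$
so that $B'n=3N\bar m$. Choose $A_7$, depending only on $N$, so that $r=A_7n$ satisfies $r\ge2NA_6j_0+1$.

Let $\Lambda\subset\Lambda_{B'n}$ be the Lie ring generated by $\mathfrak w$. Put $\Sigma=\exp(p\Lambda)$ and $\Lambda'=\Lambda+\varpi^\ell\mathfrak g$. By Lemma 5.1(1) and Lemma 6.1,
$$\int\!\!\int_\Sigma\Psi(sx)\,ds\,d\mu(x)\le\tfrac1{20}+O(R^{3N\bar m-1-B'n})\le\tfrac1{12}.$$
Let $\Omega_2$ be the set where the inner integral is less than $1/3$. Then $\mu(\Omega_2)\ge3/4$. For $x\in\Omega_2$, the point $sx$ is generic for more than two thirds of the $s\in\Sigma$. Now let $x,gx\in\Omega_2$ with $\operatorname{dist}(g)\le R^{-r}$.

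*Step 1: removing the displacement along $\mathfrak w$.* The map $(w,v,z)\mapsto\exp(w)\exp(v)\exp(z)$ is an isometry from $\varpi^r(\mathfrak w\oplus\mathfrak r\oplus\mathfrak g_0)$ onto the congruence subgroup of level $\varpi^r$. For $s\in\Sigma$, let $w(s)$ be the first coordinate of $sg_ps^{-1}$, and put $s'=\exp(-w(s))s\in\Sigma$.

We claim that $s\mapsto s'$ preserves Haar measure. Write $\Sigma_i=\exp(p^i\Lambda)$, and suppose $s_1\in\Sigma_is_2$. Since $g_p\equiv1\bmod p$, we have $s_1g_ps_1^{-1}\equiv s_2g_ps_2^{-1}\bmod p^{i+1}$. As $\mathfrak w$ is a direct summand of $\mathfrak g$, this gives $w(s_1)-w(s_2)\in p^{i+1}\mathfrak w\subset p^{i+1}\Lambda$. So $s_1'\in\Sigma_is_2'$, and $s_1'\in\Sigma_{i+1}s_2'$ holds exactly when $s_1\in\Sigma_{i+1}s_2$. The map therefore permutes each $\Sigma/\Sigma_i$, which proves the claim.

Hence there is $s$ such that $x'=sx$ and $y'=s'gx$ are both generic. We have
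$$y'=\exp(v)\,c\,x',\qquad v\in\varpi^r\mathfrak r,\qquad c=(g_\infty,\exp z),\quad z\in\varpi^r\mathfrak g_0.$$
The element $c$ commutes with $L$, and $\operatorname{dist}(c)\le R^{-r}$. So for $k'\in K$,
$$a^mk'y'=\exp(\operatorname{Ad}(a^mk')v)\;c\;a^mk'x'.\tag{6.1}$$

*Step 2: $\|v\|\le R^{-\bar m}$.* Suppose not. Write $v=\sum_{d\ge1}v^{(d)}$, where $v^{(d)}$ is isotypic of highest weight $d$. Let $m$ be the largest integer with $R^{md}\|v^{(d)}\|\le R^{-1}$ for all $d$. The choice of $r$ gives $m\ge A_6j_0$, and our assumption gives $m\le\bar m$.

By maximality, $R^{md}\|v^{(d)}\|>R^{-2N-1}$ for some $d$. By (2.5), there is $k\in K$ such that the weight $d$ component of $\operatorname{Ad}(k)v^{(d)}$ has norm $\|v^{(d)}\|$. Let $v^+\in\mathfrak r$ be the positive weight part of $\operatorname{Ad}(a^mk)v$. Then
$$R^{-2N-1}<\|v^+\|\le R^{-1}.\tag{6.2}$$

For $k'\in K_{j_0}k$ we have $\|\operatorname{Ad}(a^mk')v-v^+\|\le R^{-j_0}$. Indeed, replacing $k$ by $k'$ changes $\operatorname{Ad}(k)v^{(d)}$ by an isotypic vector of norm at most $R^{-j_0}\|v^{(d)}\|$, which $a^m$ expands by at most $R^{md}$. And the part of $\operatorname{Ad}(a^mk)v$ of nonpositive weight has norm at most $R^{-r}$.

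By (6.1), $\nu_{m,j_0,k}(y')$ is therefore within $R^{-j_0}$ of $\exp(v^+)_*\nu_{m,j_0,k}(x')$. Both points are generic, so $\delta(\exp v^+)\le R^{2-j_0}$. Lemma 5.1(3) gives $v^+\in\Lambda_{n+5N(2N+1)}$. By Lemma 5.2, $v^+\in\varpi^{2N+1}\mathfrak r$. This contradicts (6.2).

*Step 3: $\operatorname{Ad}(c_p)$ preserves $\Lambda'$.* Put $j_1=n+5N\ell+2\le7N\ell$ and $m=A_6j_1$. Then $2Nm+j_1\le\bar m$. By Step 2, $\|\operatorname{Ad}(a^mk')v\|\le R^{-j_1}$ for all $k'\in K$. So (6.1) and genericity give $\delta(c)\ll R^{1-j_1}$.

By (5.1), $\operatorname{Ad}(c_p)\mathcal N_{B'n}\subset\mathcal N_{j_1-2}$, and hence $\operatorname{Ad}(c_p)\mathfrak w\subset\Lambda_{n+5N\ell}$. Since $\operatorname{Ad}(c_p)$ preserves $\mathfrak g_1$, Lemma 5.2 gives $\operatorname{Ad}(c_p)\mathfrak w\subset\mathfrak w\oplus\varpi^\ell\mathfrak r$. As $\mathfrak w$ generates $\Lambda$ and $\Lambda'$ is a Lie ring, $\operatorname{Ad}(c_p)$ preserves $\Lambda'$.

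Finally, $g_p=s'^{-1}\exp(v)c_ps$. The elements $s$ and $s'$ preserve $\Lambda$, and $\exp(v)\equiv1\bmod\varpi^\ell$ by Step 2. So $\operatorname{Ad}(g_p)$ preserves $\Lambda'$. ∎

## 7. A closing lemma

**Proposition 7.1.** *Let $r\ge1$ be an integer, and let $\mathfrak m\supset\mathfrak h$ be $R^{A_8r}$-minimal with $\operatorname{ht}\mathfrak m\le R$. Let $\Lambda'\subset\mathfrak g$ be a $\theta$-stable submodule and let $\mu(\Omega_2)\ge3/4$. Suppose that $\operatorname{Ad}(g_p)$ preserves $\Lambda'$ whenever $x,gx\in\Omega_2$ and $\operatorname{dist}(g)\le R^{-r}$. Then*
$$\varpi^{A_8r}[\mathfrak m(\mathbb Z_p),\Lambda']\subset\Lambda'.$$

*Proof.* By Lemma 4.1 and (2.2), there is a set $\Omega\subset\Omega_1\cap\Omega_2$ of diameter at most $R^{-r}$, at height at most $R^{O(1)}$, with $\sigma:=\mu(\Omega)\ge R^{-O(r)}$. Put $m_i=C^ir$ for $1\le i\le N^4+1$. Here $C$ is a large integer depending only on $N$, and the implicit constants below do not depend on $C$.

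*Step 1: many returns.* Consider the function $x\mapsto\int_K\int_K1_\Omega(ka^mk'x)\,dk\,dk'$. By Lemma 2.2 and Chebyshev's inequality, it is at least $\sigma/2$ outside a set of measure $4\sigma^{-1}R^{6-2m/A_1}$. So if $C$ is large, there is $x\in\Omega$ at which it is at least $\sigma/2$ for every $m=m_i$. Write $x=h\hat\Gamma$ with $h\in\hat H$, and write $h=b\lambda$ as in (2.1). Then $|b_\infty|\le R^{O(1)}$.

Call $\xi\in Ka^mK$ a *return at scale $m$* if $\xi x\in\Omega$. For such a return, choose $g$ with $\xi x=gx$ and $\operatorname{dist}(g)\le R^{-r}$. Then $\gamma_\xi=b^{-1}g^{-1}\xi b$ lies in $\mathrm{SL}_N(\mathbb Z[1/p])$. At the two places this reads
$$\gamma_\xi=b_\infty^{-1}g_\infty^{-1}b_\infty,\qquad\gamma_\xi=b_p^{-1}g_p^{-1}\xi\, b_p.\tag{7.1}$$
Let $\mathcal O\subset\operatorname{End}(\mathfrak g)$ be the $\mathbb Z_p$-algebra of maps preserving $\operatorname{Ad}(b_p^{-1})\Lambda'$. The hypothesis applies to $g^{-1}$ as well as to $g$. So by (2.4) and (7.1), $R^{2Nm}\operatorname{Ad}(\gamma_\xi)$ is an integer matrix with entries at most $R^{O(m)}$, and it lies in $\mathcal O$.

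*Step 2: an associative algebra.* Let $\mathcal A_i\subset\operatorname{End}(\mathfrak{sl}_N(\mathbb Q))$ be the unital $\mathbb Q$-algebra generated by the $\operatorname{Ad}(\gamma_\xi)$ for the returns at scales $m_1,\dots,m_i$. For dimension reasons there is $i\le N^4$ with $\mathcal A_i=\mathcal A_{i+1}=:\mathcal A$.

The algebra $\mathcal A_i$ is spanned by products of fewer than $N^4$ generators. So $\mathcal A$ has a basis of integer matrices in $\mathcal O$ with entries at most $R^{O(m_i)}$. Let $w\in\mathcal W(\mathbb Z)$ be the wedge product of this basis, so that $\|w\|\le R^{O(m_i)}$. The $\mathbb Z_p$-span of the basis has index $\|w\|_p^{-1}\le\|w\|$ in $(\mathcal A\otimes\mathbb Q_p)\cap\operatorname{End}(\mathfrak g)$. Hence
$$\varpi^{O(m_i)}\big((\mathcal A\otimes\mathbb Q_p)\cap\operatorname{End}(\mathfrak g)\big)\subset\mathcal O.\tag{7.2}$$

*Step 3: $w'=\lambda^{-1}w$ is fixed by $\mathbf H$.* Let $\xi$ be a return at scale $m=m_{i+1}$. Then $\operatorname{Ad}(\gamma_\xi)\mathcal A=\mathcal A$, so $\gamma_\xi w=\chi w$ for some $\chi\in\mathbb Q$. Since $\gamma_\xi^{\pm1}$ preserve $\mathcal W(\mathbb Z[1/p])$, we have $\chi\in\pm p^{\mathbb Z}$. The real part of (7.1) shows that $\chi$ is an eigenvalue of $g_\infty^{-1}$, so $|\chi-1|\ll R^{-1}$. Thus $\chi=1$. The $p$-adic part of (7.1) now gives
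$$\|\xi b_pw\|=\|g_pb_pw\|\le1.$$

By Step 1 and Fubini's theorem, there is $k'\in K$ such that $\|a^mu(t)k'b_pw\|\le1$ for a set of $t\in\mathbb Z_p$ of measure at least $\sigma/2$. On this set, the positive weight part of $u(t)k'b_pw$ has norm at most $R^{-m}$. By (2.5), its supremum over $\mathbb Z_p$ is $\|(b_pw)_1\|$. So (2.6) yields
$$\|(b_pw)_1\|\le R^{-Cm_i+O(r)}.$$
On the other hand, $hw'=bw$, $\|b_\infty w\|\le R^{O(m_i)}$ and $\|b_pw\|\le1$. If $C$ is large, Lemma 4.4 shows that $\mathbf H$ fixes $w'$. We fix such a $C$.

*Step 4: $\mathfrak m$ annihilates $w'$.* Let $\mathfrak n\supset\mathfrak h$ be any $\mathbb Q$-subalgebra. The perfect group $\mathbf H$ fixes $v_{\mathfrak n}$, so $\lambda v_{\mathfrak n}=b^{-1}v_{\mathfrak n}$ at both places. Thus $\lambda v_{\mathfrak n}$ is a primitive integer vector, and the heights of $\mathfrak n$ and $\operatorname{Ad}(\lambda)\mathfrak n$ differ by a factor of at most $R^{O(1)}$.

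In particular, $\operatorname{Ad}(\lambda)\mathfrak m$ has height at most $R^{O(1)}$. Now let $\mathfrak n$ be the annihilator of $w'$ in $\mathfrak m$. It contains $\mathfrak h$ by Step 3. The algebra $\operatorname{Ad}(\lambda)\mathfrak n$ is the annihilator of $w$ in $\operatorname{Ad}(\lambda)\mathfrak m$, so $\operatorname{ht}\mathfrak n\le R^{O(m_i)}$. If $A_8$ is large, minimality forces $\mathfrak n=\mathfrak m$.

Therefore $\operatorname{ad}(y)\mathcal A\subset\mathcal A$ for all $y\in\operatorname{Ad}(\lambda)\mathfrak m$. Since $1\in\mathcal A$, this gives $\operatorname{ad}(y)\in\mathcal A$. Finally, $\operatorname{Ad}(h_p)$ preserves $\mathfrak m(\mathbb Q_p)$, so $\operatorname{Ad}(\lambda)\mathfrak m(\mathbb Q_p)=\operatorname{Ad}(b_p^{-1})\mathfrak m(\mathbb Q_p)$. The proposition follows from (7.2), because $m_i\le C^{N^4}r$. ∎

## 8. Proofs of Theorems 1.1 and 1.3

**Proposition 8.1.** *Let $p$ be good for a perfect group $\mathbf H$, and let $R\ge\max(p,q)$ be a real number. Let $\mathfrak m\supset\mathfrak h$ be $R^{A_9}$-minimal with $\operatorname{ht}\mathfrak m\le R$. Then $\mathfrak m$ is the Lie algebra of a perfect group $\mathbf M$, it is generated by $\mathfrak h$ as an ideal, and for every Lipschitz function $f$ on $X_q$,*
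$$|\mu_{\mathbf H}(f)-\mu_{\mathbf M}(f)|\ll R^{-1}\|f\|_{\rm Lip}.$$

*Proof.* At the cost of doubling $A_9$, we may assume that $R$ is a power of $p$. The first two claims follow from Lemma 3.1. They imply that $p$ is good for $\mathbf M$, with the same triple. Also $\hat H\subset\hat M$, since $\widetilde{\mathbf H}\to\mathbf M$ lifts to $\widetilde{\mathbf M}$. Assume $\|f\|_{\rm Lip}\le1$, and write $\mu=\hat\mu_{\mathbf H}$.

Let $B$ be a large integer, chosen below in terms of $N$. Apply Proposition 6.2, and then Proposition 7.1 with $r=A_7n$. This is allowed if $A_9$ is large in terms of $B$. We obtain
$$\varpi^{A_8r}[\mathfrak m(\mathbb Z_p),Z]\subset\Lambda+\varpi^{Bn}\mathfrak g.$$
Split $\mathfrak m(\mathbb Z_p)=\mathfrak m^{\le0}\oplus\mathfrak m^+$ according to weights. The map $\operatorname{ad}Z$ is invertible on $\mathfrak m^+$, so $\varpi^{A_8r}\mathfrak m^+\subset\Lambda+\varpi^{Bn}\mathfrak g$.

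Choose $j>A_8r$ such that $\mu(\operatorname{ht}>R^j)\le R^{-1}$. By Lemma 4.1 we can take $j\ll n$, with a constant independent of $B$. Put $U^+=\exp(\varpi^j\mathfrak m^+)$. Every $u\in U^+$ is congruent modulo $\varpi^{Bn}$ to an element of $\exp(p\Lambda)$. So Lemma 5.1(1) gives $\delta(u)\ll R^{-Bn}$.

We finish with Margulis's thickening argument. For $m\geq1$ put $\phi(x)=\int_{U^+}f(a^mux)\,du$. Since $\mu$ is $a$-invariant,
$$|\mu(\phi)-\mu_{\mathbf H}(f)|\ll R^{2Nm-Bn}.\tag{8.1}$$

The group $Q=\exp(\varpi^j\mathfrak m(\mathbb Z_p))$ contains $K_j$. It is the product $\exp(\varpi^j\mathfrak m^{\le0})U^+$, and its Haar measure is the product measure. Conjugation by $a^m$ keeps the first factor inside $\mathrm{SL}_N(\mathbb Z_p)$, and $f$ is invariant under that group. Hence
$$\phi(x)=\int_Qf(a^mgx)\,dg.$$
So $\phi$ is $Q$-invariant, and by Lemma 2.2,
$$\|\phi-\mu_{\mathbf M}(f)\|_{L^2(\hat\mu_{\mathbf M})}\ll R^{3j-m/A_1}.$$

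The function $\phi$ is also Lipschitz in the real direction, uniformly in $m$. It therefore varies by $O(R^{-j})$ on each set $\mathsf B_jx$. By Lemma 4.3(1), every $x\in\hat M\hat\Gamma/\hat\Gamma$ with $\operatorname{ht}(x)\le R^j$ satisfies
$$|\phi(x)-\mu_{\mathbf M}(f)|\ll R^{-j}+R^{O(j)-m/A_1}.$$
Choose $m\ll j$ so that the right side is $\ll R^{-1}$. Integrating against $\mu$ gives $|\mu(\phi)-\mu_{\mathbf M}(f)|\ll R^{-1}$.

We have $m\ll n$ with a constant independent of $B$. So we may fix $B$, in terms of $N$, such that $Bn\ge2Nm+1$. Then (8.1) completes the proof. ∎

*Proof of Theorem 1.3.* Put $\kappa_2=1/(2A_9^{N^2})$. If $\operatorname{ht}\mathbf H\le V$, take $\mathbf M=\mathbf H$. Otherwise put $R=(\operatorname{ht}\mathbf H)^{\kappa_2}$, so that $R\ge V_1^{\kappa_2}q\operatorname{ht}\mathbf G$. By Lemma 2.1, $\mathbf H$ has a good prime $p\ll\log R$. If $V_1$ is large, then $p\le R$.

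Start with $\mathfrak m_0=\operatorname{Lie}(\mathbf G)$ and $R_0=R$. If $\mathfrak m_i$ is not $R_i^{A_9}$-minimal, put $R_{i+1}=R_i^{A_9}$, and let $\mathfrak m_{i+1}$ be a proper subalgebra of $\mathfrak m_i$ containing $\mathfrak h$ with height at most $R_{i+1}$. This process stops after fewer than $N^2$ steps. Proposition 8.1 then gives a perfect group $\mathbf H\subset\mathbf H_1\subset\mathbf G$ with
$$\operatorname{ht}\mathbf H_1\le(\operatorname{ht}\mathbf H)^{1/2},\qquad|\mu_{\mathbf H}(f)-\mu_{\mathbf H_1}(f)|\ll(\operatorname{ht}\mathbf H)^{-\kappa_2}\|f\|_{\rm Lip}.$$

If $\operatorname{ht}\mathbf H_1>V$, repeat the argument with $\mathbf H_1$ and a prime that is good for it. Continue until a group $\mathbf M$ of height at most $V$ is reached. At each step the height drops to at most its square root, and all heights before the last exceed $V$. So the errors sum to $O(V^{-\kappa_2})\|f\|_{\rm Lip}$.

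Each Lie algebra in the chain generates the next one as an ideal. Hence an ideal of $\operatorname{Lie}(\mathbf M)$ that contains $\mathfrak h$ contains all of them. ∎

*Proof of Theorem 1.1.* Multiplicative constants may now depend on $\mathbf G$ and $\Gamma$, while exponents still depend only on $N$. We may assume that $H$ is nontrivial and $\|f\|_{\rm Lip}\le1$. Passing to a finite cover, we may also assume $\Gamma=G\cap\Gamma(q)$, so that $X\subset X_q$.

Fix a small $c_1>0$, and then $c_2>0$ small compared with $c_1$, both in terms of $N$. Put $T=V^{c_2}$. If $\operatorname{mht}(Hx_0)\ge T$, the theorem holds trivially with $S=G^0$, provided $\kappa_1\le c_2$. So we may assume $\operatorname{ht}(x_0)\le T$.

*Moving the base point.* Write $x_0=g\gamma\Gamma(q)$ with $g\gamma\in G$, $\gamma\in\mathrm{SL}_N(\mathbb Z)$ and $|g|\ll T^{O(1)}$. The group $\mathbf G'=\gamma\mathbf G\gamma^{-1}$ has real points $g^{-1}Gg$. Its height is $\|g^{-1}v_{\operatorname{Lie}(\mathbf G)}\|\ll T^{O(1)}$.

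Since $\gamma$ normalizes $\Gamma(q)$, the map $\psi(y\Gamma(q))=gy\gamma\Gamma(q)$ is well defined. It identifies $X'=\mathbf G'(\mathbb R)\Gamma(q)/\Gamma(q)$ with $X$, and the $g^{-1}Hg$-orbit of the identity coset with $Hx_0$.

By the Borel density theorem for groups generated by unipotent elements, $g^{-1}Hg=\mathbf H(\mathbb R)^0$ for a perfect $\mathbb Q$-group $\mathbf H\subset\mathbf G'$. No $\mathbb Q$-simple quotient of $\mathbf H$ is compact over $\mathbb R$. By §2.3, $\psi_*\mu_{\mathbf H}=\mu_{Hx_0}$.

*The intermediate group.* Apply Theorem 1.3 to $\mathbf H\subset\mathbf G'$ with $V^{c_1}$ in place of $V$. This is allowed if $c_2$ is small and $V_0$ is large. Let $\mathbf M$ be the resulting group, and put $S=g\mathbf M(\mathbb R)^0g^{-1}$.

A $\mathbb Q$-simple quotient of $\mathbf M$ that is compact over $\mathbb R$ would kill $\mathbf H$. This is impossible, since $\mathfrak h$ generates $\mathfrak m$ as an ideal. So $Sx_0$ is periodic and $\psi_*\mu_{\mathbf M}=\mu_{Sx_0}$. By Lemma 4.3(2),
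$$\operatorname{vol}(Sx_0)\ll|g|^{O(1)}V^{O(c_1)}.$$
Hence $\operatorname{vol}(Sx_0)\le V$ if $c_1$ is small and $V_0$ is large.

*The test function.* By Lemma 4.2 for $\mathbf G'$, the restriction of $f\circ\psi$ to $X'\cap\{\operatorname{ht}\le2T\}$ has Lipschitz constant $\ll T^{O(1)}$ for the metric of $X_q$. Extend this restriction to a function $\tilde f$ on $X_q$ with $|\tilde f|\ll1$ and $\|\tilde f\|_{\rm Lip}\ll T^{O(1)}$.

By Lemmas 2.1 and 4.1, $\mu_{\mathbf M}(\operatorname{ht}>T)\ll(\log V)^{2N}T^{-1/N^2}$. The function $\log\operatorname{ht}$ is Lipschitz. Applying Theorem 1.3 to a cutoff of it gives
$$\mu_{\mathbf H}(\operatorname{ht}>2T)\le\mu_{\mathbf M}(\operatorname{ht}>T)+O(V^{-\kappa_2c_1}).$$
Applying Theorem 1.3 to $\tilde f$, we conclude that
$$|\mu_{Hx_0}(f)-\mu_{Sx_0}(f)|\ll V^{O(c_2)-\kappa_2c_1}+(\log V)^{2N}V^{-c_2/N^2}.$$
If $c_2$ is small compared with $c_1$, this is $\ll V^{-\kappa_1}$ with $\kappa_1=c_2/(2N^2)$. Since $\operatorname{mht}(Hx_0)\gg1$ by Minkowski's theorem, the theorem follows. ∎

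## References

[AELM] M. Aka, M. Einsiedler, H. Li, A. Mohammadi, *On effective equidistribution for quotients of SL(d,ℝ)*, arXiv:1607.08464.

[BS] M. Burger, P. Sarnak, *Ramanujan duals II*, Invent. Math. 106 (1991).

[Cl] L. Clozel, *Démonstration de la conjecture τ*, Invent. Math. 151 (2003).

[C] B. Conrad, *Reductive group schemes*, in: Autour des schémas en groupes I, Panor. Synthèses 42–43 (2014).

[CHH] M. Cowling, U. Haagerup, R. Howe, *Almost L² matrix coefficients*, J. Reine Angew. Math. 387 (1988).

[DM] S. G. Dani, G. Margulis, *Limit distributions of orbits of unipotent flows and values of quadratic forms*, Adv. Soviet Math. 16 (1993).

[DDMS] J. Dixon, M. du Sautoy, A. Mann, D. Segal, *Analytic pro-p groups*, 2nd ed., Cambridge University Press, 1999.

[ELMW] M. Einsiedler, E. Lindenstrauss, A. Mohammadi, A. Wieser, *Effective equidistribution of semisimple adelic periods and representations of quadratic forms*, arXiv:2503.21068.

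[EMMV] M. Einsiedler, G. Margulis, A. Mohammadi, A. Venkatesh, *Effective equidistribution and property (τ)*, J. Amer. Math. Soc. 33 (2020).

[EMV] M. Einsiedler, G. Margulis, A. Venkatesh, *Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces*, Invent. Math. 177 (2009).

[EMS] A. Eskin, S. Mozes, N. Shah, *Unipotent flows and counting lattice points on homogeneous varieties*, Ann. of Math. 143 (1996).

[GMO] A. Gorodnik, F. Maucourant, H. Oh, *Manin's and Peyre's conjectures on rational points and adelic mixing*, Ann. Sci. Éc. Norm. Supér. 41 (2008).

[KT] D. Kleinbock, G. Tomanov, *Flows on S-arithmetic homogeneous spaces and applications to metric Diophantine approximation*, Comment. Math. Helv. 82 (2007).

[LMMS] E. Lindenstrauss, G. Margulis, A. Mohammadi, N. Shah, *Quantitative behavior of unipotent flows and an effective avoidance principle*, J. Anal. Math. 153 (2024).

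[LMMSW] E. Lindenstrauss, G. Margulis, A. Mohammadi, N. Shah, A. Wieser, *An effective closing lemma for unipotent flows*, preprint, 2024.

[MS] S. Mozes, N. Shah, *On the space of ergodic invariant measures of unipotent flows*, Ergodic Theory Dynam. Systems 15 (1995).

[PR] V. Platonov, A. Rapinchuk, *Algebraic groups and number theory*, Academic Press, 1994.

[R] M. Ratner, *On Raghunathan's measure conjecture*, Ann. of Math. 134 (1991).

[W] A. Wieser, *Effective equidistribution of orbits under semisimple groups on congruence quotients*, arXiv:2407.12760.
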